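\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\uK}{\breve K}\newcommand{\fp}{\mathfrak p}
\newcommand{\ZZ}{\mathbf Z}\newcommand{\RR}{\mathbf R}
\newcommand{\hth}{\hat\theta}\newcommand{\cM}{\mathcal M}
\newcommand{\val}{\operatorname{val}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Irr}{\operatorname{Irr}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\sh}[1]{\medskip\noindent{\bf #1.}\ }
\newenvironment{st}[1]{\par\medskip\noindent{\bf #1.}\ \it}{\par\medskip}

\title[Characters at very regular elements]{On the characters of arbitrary
representations of a reductive $p$-adic group at very regular elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a nonarchimedean local field $K$,
split over an unramified extension. We show that on compact very regular
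elements the character of any irreducible representation of $G(K)$ is an
integral combination of characters of tori, all in one geometric conjugacy
class. Each character in general position of an elliptic unramified torus
arises in this way from a supercuspidal representation. Nothing is assumed
about the depth or the residual characteristic.
\end{abstract}
\maketitle

\section{Introduction}

\sh{1.1} Let $K$ be a nonarchimedean local field whose residue field $F_q$
has characteristic $p$. Let $G$ be a connected reductive group over $K$ which
splits over an unramified extension, with root system $\Phi$ and Weyl group
$W$. The character $\phi_V$ of an irreducible smooth complex representation
$V$ of $G(K)$ is a locally constant function on the regular semisimple set
\cite{HC}. For $V$ unipotent, Kim and Lusztig \cite{KmL} found its restriction
to the set $T_{cvr}$ of compact very regular elements of an unramified maximal
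torus $T$ (see 1.3). It is a constant integer, namely a multiplicity in a
Deligne--Lusztig virtual representation.

For a finite reductive group this is one case of a statement about all
irreducible characters. On the regular elements of maximal tori, each of them
is an integral combination of characters in a single geometric conjugacy
class; and a character in general position of an elliptic torus determines a
cuspidal representation \cite{DL}. Harish-Chandra's theorems on infinitesimal
characters and discrete series are the counterparts for real groups. Our aim
is to prove these statements for $G(K)$, in every depth and for every $p$.

To each geometric conjugacy class $\lambda$ of pairs $(T,\theta)$ we attach a
set $\Irr_\lambda$ of irreducible representations of $G(K)$. The class with
$\theta=1$ gives the unipotent representations. We prove the following
(Theorems 5.5, 5.6, 5.7).

(a) {\it The sets $\Irr_\lambda$ are disjoint unions of Bernstein components,
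and no two of them meet. Their supercuspidal members are compactly induced.}

(b) {\it If $V\in\Irr_\lambda$, then
$\phi_V=\sum_{\theta;(T,\theta)\in\lambda}m_V(T,\theta)\,\theta$ on $T_{cvr}$.
The $m_V(T,\theta)$ are integers, given as multiplicities, and
$\sum_\theta|m_V(T,\theta)|\le|W|^4$. If $V$ lies in no $\Irr_\lambda$, then
$\phi_V$ vanishes on every $T_{cvr}$.}

(c) {\it If $T$ is elliptic and $\theta$ is in general position, there is an
irreducible supercuspidal representation whose character on $T_{cvr}$ is
$\pm\sum_w\theta^w$, where $w$ runs over $N_G(T)(K)/T(K)$.}

(d) {\it Let $q>2|W||\Phi|+1$. Then the formula in (c) and the central
character single out this representation among all irreducible ones. Moreover,
$V$ lies in some $\Irr_\lambda$ exactly when $\phi_V$ is nonzero at some
compact very regular element, and $\lambda$ can be read off from $\phi_V$.}

In (a), (b), (c) there is no condition on $q$.

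\sh{1.2} Characterizations as in (d) go back to Henniart \cite{He} for $GL_n$.
The closest earlier work is that of Chan and Oi \cite{CO}, who compute the
characters of Yu's supercuspidal representations \cite{Yu} at very regular
elements and characterize many of them by these values; they also allow tamely
ramified tori. Statement (c) is contained in \cite{Ka,CO} when $p$ is odd, good
for $G$ and prime to $|\pi_1(G_{der})|$. For large $p$ there are character
formulas at more general elements \cite{AS,DS,Sp}. These results use sequences
of twisted Levi subgroups, as does the extension of Yu's construction to $p=2$
in \cite{FS}. For small $p$, a character $\theta$ need not determine such a
sequence (see 6.2). The cohomological construction proposed in \cite{L} makes
sense for all $p$, but the scalar product formula of \cite{Ch} also assumes
such a sequence. Decompositions related to (a) are given in \cite{La} in depth
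zero and in \cite{DF} for tame groups and large $p$. As far as we know, for
general $G$, none of (a)--(d) was known in arbitrary depth without a hypothesis
on $p$.

The compact subgroups that we use are those of Roche \cite{Ro} and Yu. Two
points allow us to use them for all $p$. First, where the defining function
fails to be concave, the failure is absorbed by the structure constants of $G$
(Lemma 2.2). Second, we reverse the usual order of proof. We begin by computing
Jacquet modules, by wall crossing in the manner of \cite{Bl,KY}. We then obtain
the intertwining from this by counting dimensions (\S4), with no use of the Lie
algebra or of centralizers. The extensions in 3.3 are modelled on the
$\beta$-extensions of \cite{BK,St}. For odd $p$, the signs in 3.4 are those of
\cite{Ge,DS}.

\sh{1.3} {\it Notation.} Let $\uK$ be the completion of a maximal unramified
extension of $K$, $\fp$ its maximal ideal, $\val$ its valuation (with values in
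$\ZZ\cup\{\infty\}$) and $F$ its Frobenius automorphism. Let $K_n$ be the fixed
field of $F^n$ and $\fp_n=\fp\cap K_n$.

By a {\it torus} of $G$ we mean a maximal torus defined and split over $\uK$.
It is {\it rational} if it is defined over $K$. For a torus $T$ we denote by
$\Phi$ its roots, by $Y$ its cocharacter group, and by $A(T)$ its apartment in
the extended building of $G(\uK)$. A vector in $Y\otimes\RR$ is {\it central}
if all roots vanish on it. The maximal bounded subgroup of $T(\uK)$ is
$T_0=T_*\times T_1$, where $T_1=(1+\fp)\otimes Y$ and $T_*$ consists of the
elements of finite order prime to $p$. We regard $T_*$ also as a torus over
$\bar F_q$.

Let $T$ be rational. Then $A(T)^F$ is an affine space under $Y^F\otimes\RR$.
We call $T$ {\it elliptic} if $Y^F$ is central; then $T(K)=Z(K)T_0^F$, where
$Z$ is the maximal $K$-split central torus of $G$. We put
$$T_{cvr}=\{\gamma\in T_0^F;\ \alpha(\gamma)\notin1+\fp
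\text{ for all }\alpha\in\Phi\}.$$
A {\it pair} $(T,\theta)$ consists of a rational torus and a smooth character
of $T_0^F$. We write $\theta_n=\theta\circ\Nm$, where
$\Nm:T_0^{F^n}\to T_0^F$ is the norm, which is surjective. Two pairs are
{\it geometrically conjugate} if $(T,\theta_n)$, $(T',\theta'_n)$ are conjugate
under $G(K_n)$ for some $n$. A geometric conjugacy class contains at most $|W|$
pairs with a given $T$.

For $x$ in the building, $P_x\subset G(\uK)$ is the parahoric subgroup and
$P_x^+$ its prounipotent radical. The subgroups of $P_x$ that we meet are
inverse limits of (perfect) algebraic groups over $\bar F_q$; we apply Lang's
theorem to them freely. Representations are smooth, and $\langle\,,\rangle$ is
the multiplicity pairing for a compact group.

\section{The groups attached to a character}

\sh{2.1} In this section $T$ is a rational torus and $\theta$ is a smooth
character of $T_1^F$. Let $n$ be such that $T$ splits over $K_n$. For
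$\mu\in Y$ let $c(\mu)$ be the least integer $c\ge0$ such that
$\theta_n\circ\mu$ is trivial on $1+\fp_n^{c+1}$. It is independent of $n$,
since unramified norms are surjective on each group of this filtration. We have
$c(F\mu)=c(-\mu)=c(\mu)$. We set $c_\alpha=c(\alpha^\vee)$.

Choose a Chevalley system $(u_\alpha)_{\alpha\in\Phi}$ over $K_n$. For
nonproportional roots $\alpha,\beta$, the commutator of $u_\alpha(a)$ and
$u_\beta(b)$ is $\prod u_{i\alpha+j\beta}(C_{ij}a^ib^j)$, where $i,j\ge1$ and
the $C_{ij}$ are integers.

\begin{st}{Lemma 2.2} If $\xi=i\alpha+j\beta$ occurs in this product, then
$c_\xi\le\max(c_\alpha,c_\beta)+2\val(C_{ij})$.
\end{st}
Clearly $c(\mu+\mu')\le\max(c(\mu),c(\mu'))$. Let $m$ be an integer which is
nonzero in $K$. By Hensel's lemma, for $b\in\fp_n^{c+1}$ the equation
$(1+ma)^m=1+m^2b$ has a solution $a\in\fp_n^{c+1}$. Hence
$c(\mu)\le c(m\mu)+2\val(m)$. So it is enough to see that
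$C_{ij}\xi^\vee\in\ZZ\alpha^\vee+\ZZ\beta^\vee$. We have
$$|\xi|^2\xi^\vee=i|\alpha|^2\alpha^\vee+j|\beta|^2\beta^\vee.$$
Inspection of the rank two systems shows that
$\xi^\vee\in\ZZ\alpha^\vee+\ZZ\beta^\vee$ unless $\alpha,\beta$ are short and
$\xi$ is long. In that case $C_{ij}=\pm2$ in type $B_2$ and $C_{ij}=\pm3$ in
type $G_2$, so that $C_{ij}\xi^\vee=\pm(i\alpha^\vee+j\beta^\vee)$. The lemma
follows.

\sh{2.3} The Chevalley system makes each root an affine function on $A(T)$. For
$x\in A(T)$ we define the {\it excess} of $u_\alpha(a)$ at $x$ to be
$$\val(a)+\alpha(x)-c_\alpha/2.$$
It does not depend on the Chevalley system. Let $u_\alpha(a)$, $u_\beta(b)$ have
excesses $e,e'$. By 2.2:

(a) {\it if $\beta\ne\pm\alpha$, the factor indexed by $i\alpha+j\beta$ of their
commutator has excess at least $ie+je'+\min(c_\alpha,c_\beta)/2$.}

\noindent If $\beta=-\alpha$, then $\val(ab)=e+e'+c_\alpha$. When this is
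positive we have, with $z=1+ab$,
\begin{equation*}
u_\alpha(a)u_{-\alpha}(b)u_\alpha(-a)
=u_{-\alpha}(b/z)\,\alpha^\vee(z)\,u_\alpha(-a^2b/z).\tag{b}
\end{equation*}

Let $L_x\subset P_x$ be the group generated by $T_0$ and the root elements of
excess $\ge0$. Let $J_x$ be the group generated by $T_1$ and the root elements
of excess $>0$. We set $H_x=L_x\cap P_x^+$, $S_x=L_x/H_x$ and
$$\Phi_x=\{\alpha;\ c_\alpha=0,\ \alpha(x)\in\ZZ\},\qquad
\Psi_x=\{\alpha;\ c_\alpha>0,\ \alpha(x)-c_\alpha/2\in\ZZ\}.$$
Both sets are stable under $\alpha\mapsto-\alpha$.

\begin{st}{Lemma 2.4} Let $U^+,U^-$ be the unipotent radicals of two opposite
Borel subgroups containing $T$.

(a) $L_x\cap U^\pm$ is the product, in any order, of its root subgroups, which
consist of the elements of excess $\ge0$. We have
$J_x=(J_x\cap U^-)T_1(J_x\cap U^+)$, and $J_x\cap U^\pm$ is described in the
same way with excess $>0$. The same holds for $H_x$, excess $0$ being allowed
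for $\alpha\in\Psi_x$.

(b) $S_x$ is connected reductive, with maximal torus $T_*$ and root system
$\Phi_x$.

(c) $J_x$ is normal in $L_x$. The group $X=H_x/J_x$ is commutative, and it is a
direct sum of lines $X_\alpha$, $\alpha\in\Psi_x$.

(d) $\theta_n$ extends uniquely to a character $\hth_n$ of $J_x^{F^n}$ which is
trivial on root elements. It is invariant under $L_x^{F^n}$. The form
$\hth_n([h,h'])$ on $X^{F^n}$ pairs $X_\alpha^{F^n}$ perfectly with
$X_{-\alpha}^{F^n}$ and trivially with the other lines.
\end{st}
By 2.3(a), the families of root subgroups that define $L_x$ and $J_x$ are closed
under commutators of nonopposite roots. Since also $c_\alpha\ge0$, they are
given by quasi-concave functions in the sense of \cite[6.4.8]{BT}. By
\cite[6.4.9]{BT}, the group generated by such a family is $U'U''N'$. Here $U'$,
$U''$ are the products, in any order, of the positive and of the negative
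members of the family, and $N'$ is generated by the intersections of $N_G(T)$
with the rank one subgroups generated by opposite members. This holds over
$\uK$ and over $K_n$. For the family defining $J_x$, 2.3(b) shows that $N'$ lies
in the group generated by the $\alpha^\vee(1+\fp^{c_\alpha+1})$, or by the
$\alpha^\vee(1+\fp_n^{c_\alpha+1})$ when we work over $K_n$. This gives (a) for
$L_x$ and $J_x$, and the existence of $\hth_n$.

If $u'u''\nu\in L_x$ lies in $P_x^+$, where $u'\in U^+$, $u''\in U^-$,
$\nu\in N_G(T)$ are in $L_x$, then each factor lies in $P_x^+$, by the Bruhat
decomposition of $P_x/P_x^+$. This gives (a) for $H_x$. The group $S_x$ is
generated by $T_*$ and the root subgroups of $P_x/P_x^+$ indexed by $\Phi_x$,
and it has dimension $\dim T+|\Phi_x|$. Since $\Phi_x=-\Phi_x$, it is reductive.
This proves (b).

By 2.3(a),(b), the commutator of a generator of $L_x$ with a generator of $J_x$
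lies in $J_x$; if both are defined over $K_n$, it lies in the kernel of
$\hth_n$. The same is true of the commutator of $u_\alpha(a)$, $u_\beta(b)$ of
excess $0$, with $\alpha,\beta\in\Psi_x$, except that for $\beta=-\alpha$ the
value of $\hth_n$ is $\theta_n(\alpha^\vee(1+ab))$. Here $\val(ab)=c_\alpha$, so
this pairing is perfect. Now (c) and (d) follow.

\sh{2.5} To pass from $K_n$ to $K$ we use $l$-adic local systems ($l\ne p$),
identifying $\bar{\mathbf Q}_l$ with $\mathbf C$. Let $\Gamma$ be a connected
algebraic group over $F_q$. Let $\cM$ be a local system of rank one on $\Gamma$,
with a Frobenius structure which is the identity on the stalk at $1$. Let $t_m$
be its trace function on $\Gamma^{F^m}$. The following is well known.

(a) {\it If $t_m$ is a character for all multiples $m$ of some integer, then
every $t_m$ is a character. In that case, if one $t_m$ is trivial, then all are.}

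\noindent Indeed, by Chebotarev's theorem the inverse image of $\cM$ under
multiplication is $\cM\boxtimes\cM$, and the Frobenius structures agree because
they agree at $(1,1)$. It follows that the Lang covering for $F^m$ trivializes
$\cM$. So $\cM$ is attached to a character of $\Gamma^{F^m}$, and this character
is trivial if $t_m$ is.

Now let $x\in A(T)^F$, so that $L_x,H_x,J_x$ are $F$-stable. We work modulo a
sufficiently small congruence subgroup. The Lang covering attaches to $\theta$ a
local system on $T_1$ with trace functions $\theta_m$. Let $\cM$ be its inverse
image under the projection $J_x\to T_1$ given by 2.4(a). For multiples $m$ of
$n$ its trace function is $\hth_m$, which is $F$-invariant by 2.4(d). Hence
$F^*\cM\cong\cM$. We normalize this isomorphism at $1$. By (a) we obtain
characters $\hth_m$ of $J_x^{F^m}$ for all $m\ge1$. We write $\hth$, or
$\hth_x$, for $\hth_1$. It extends $\theta$.

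(b) {\it The character $\hth$ is invariant under $L_x^F$. It is trivial on
$(N\cap J_x)^F$ if $N$ is the unipotent radical of a parabolic $K$-subgroup
containing $T$. For $y\in A(T)^F$ we have $\hth_x=\hth_y$ on
$(J_x\cap J_y)^F$.}

(c) {\it The form $\hth([h,h'])$ on $X^F$ is nondegenerate. If
$\Psi',\Psi''\subset\Psi_x$ are $F$-stable and $\Psi'\cap-\Psi''=\emptyset$,
then the corresponding subgroups of $X^F$ are orthogonal.}

\noindent Each of these assertions says that a certain function $t_1$ on a
connected group is trivial, or is nontrivial. (The intersections in (b) are
connected by 2.4(a). For (c) use the inverse image of $\cM$ under
$h'\mapsto[h,h']$, $h\in H_x^F$.) So they follow from (a) and 2.4(d).

\sh{2.6} We call $(L,J,\hth)=(L_x,J_x,\hth)$ the {\it datum} attached to
$(T,\theta,x)$, and we write $H,S,\Psi$ for $H_x,S_x,\Psi_x$. A {\it torus of
$L$} is an $L$-conjugate of $T$. The tori $T'$ of $L$ for which $T'_*$ has a
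given image in $S$ form a homogeneous space $H/T'_1$. Hence:

(a) {\it each $F$-stable maximal torus of $S$ comes from a rational torus of $L$,
which is unique up to conjugation by $H^F$.}

Let $T'$ be a rational torus of $L$ and let $\theta'$ be the restriction of
$\hth$ to $T_1'^F$. Since $T'_1$ is commutative, $\theta'_n$ is the restriction
of $\hth_n$. If $T,T'$ split over $K_n$, they are conjugate under $L^{F^n}$,
which fixes $\hth_n$. Using 2.5(a) we deduce:

(b) {\it the datum attached to $(T',\theta',x)$ is again $(L,J,\hth)$.}

\section{Extensions of Heisenberg representations}

\sh{3.1} We fix a datum $(L,J,\hth)$ at $x$. By 2.5(c), $H^F$ has a unique
irreducible representation $\eta$ on which $J^F$ acts by $\hth$. It has dimension
$q^{|\Psi|/2}$, and its character vanishes outside $J^F$.

A {\it direction} is a couple $(T,v)$, where $T$ is a rational torus of $L$ and
$v\in Y^F\otimes\RR$. Let $M$, $N$, $N^-$ be the Levi subgroup and the unipotent
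subgroups of $G$ whose roots are zero, positive, negative on $v$. They are
defined over $K$. Applying \S2 to $M$ and $(T,\hth|_{T_1^F},x)$, we get a datum
$(L_M,J_M,\hth)$ for $M$, and objects $H_M,S_M,\eta_M$. The images of $L_M$ and
$N\cap L$ in $S$ are a Levi subgroup $S_M$ and the unipotent radical of an
$F$-stable parabolic subgroup. We set
$$N_L=(N\cap L)^F,\quad N_H=(N\cap H)^F,\quad N_S=N_L/N_H,\quad Q_v=N_LH^F.$$
For a representation $\tau$ of $L^F$, let $r_v(\tau)$ be the representation of
$L_M^F$ on the $N_L$-fixed vectors. If $(T',v')$ is a direction for $L_M$, then
$r_{v'}r_v=r_{v+tv'}$ for small $t>0$. If $y=x+tv$ with small $t>0$, then 2.4(a)
gives $J_y^F=N_LJ^F$ and $H_y^F=J_y^FH_M^F$.

\begin{st}{Lemma 3.2} (a) We have $\eta^{N_H}\cong\eta_M$. Averaging over $N_H$
is a bijection $\eta^{N^-_H}\to\eta^{N_H}$.

(b) There is a unique extension $\eta_v$ of $\eta$ to $Q_v$ with a nonzero
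$N_L$-fixed vector. In it, $N_L$ fixes all of $\eta^{N_H}$.

(c) For two directions $(T,v),(T,v')$, the extensions $\eta_v,\eta_{v'}$ agree on
$Q_v\cap Q_{v'}$.
\end{st}
By 2.5(b),(c), the groups $N_H,N^-_H$ act through isotropic subgroups
$X_+^F,X_-^F$ of $X^F$ which are in duality. So $\eta^{N_H}$ has dimension
$\dim\eta/|X_+^F|=\dim\eta_M$. Averaging over $N_H$ and then over $N_H^-$ acts on
$\eta^{N^-_H}$ as the scalar $|X_+^F|^{-1}$. This proves (a).

We prove (b). Let $y$ be as in 3.1 and let $\eta_y$ be the analogue of $\eta$ for
$H_y^F$. The representation $\Ind_{H_y^F}^{Q_v}\eta_y$ has the same dimension as
$\eta$, and $J^F$ acts on it by $\hth$. So it extends $\eta$. It has $N_L$-fixed
vectors, since $N_L$ acts trivially in $\eta_y$. In any extension, the
$N_L$-fixed vectors form an $H_M^F$-submodule of the irreducible module
$\eta^{N_H}$. Two extensions differ by a character of $N_S$. Now (b) follows.

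We prove (c). Define $y'$ from $v'$ as $y$ was defined from $v$. By construction,
$\Ind_{J_y^F}^{Q_v}\hth_y$ is a multiple of $\eta_v$, and similarly for $v'$.
Since $\hth_y=\hth_{y'}$ on $(J_y\cap J_{y'})^F$, Mackey's formula gives
$\Hom_{Q_v\cap Q_{v'}}(\eta_v,\eta_{v'})\ne0$. An element of this space commutes
with $\eta$, hence is a scalar. This proves (c).

\begin{st}{Proposition 3.3} There is a unique extension $\kappa$ of $\eta$ to
$L^F$ such that

(i) $r_v(\kappa)\ne0$ for every direction $(T,v)$;

(ii) the order of $\det\kappa$ is a power of $p$.

\noindent The extensions satisfying (i) are the twists of $\kappa$ by the
characters of $S^F$ of order prime to $p$.
\end{st}
Choose $(T,v)$ with $T_*$ maximally split in $S$ and $v$ in general position in
$Y^F\otimes\RR$. Then $N_S=Q_v/H^F$ is a Sylow $p$-subgroup of $S^F$. The
$L^F$-invariant representation $\eta$ extends to $Q_v$. It extends to the inverse
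images of the other Sylow subgroups because $H^F$ is a pro-$p$ group. Hence it has
an extension $\kappa_0$ to $L^F$ \cite[8.16, 11.31]{Is}.

On $Q_v$ we have $\kappa_0=\eta_v\otimes\psi$ for a character $\psi$ of $N_S$. Let
$\nu\in L^F$ normalize $T$. By 3.2(b), conjugation by $\nu$ takes $\eta_v$ to
$\eta_{\nu v}$. So 3.2(c) gives $\psi(u)=\psi(\nu^{-1}u\nu)$ for
$u\in Q_v\cap\nu Q_v\nu^{-1}$. By the Bruhat decomposition, $\psi$ then has the
same value at any two elements of $N_S$ which are conjugate in $S^F$. By the focal
subgroup theorem, $\psi$ extends to a character of $S^F$. After twisting we may
thus assume that $\kappa_0=\eta_v$ on $Q_v$.

Let $(T',v')$ be any direction, with groups $M',N'$. Choose a rational torus $T''$
of $L_{M'}$ with $T''_*$ maximally split in $S_{M'}$, hence in $S$. Choose a
direction $(T'',v'')$ with $v''$ in general position and close to $v'$. Its
unipotent group contains $N'$, so $r_{v''}(\kappa_0)\subset r_{v'}(\kappa_0)$.
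Conjugating by $L^F$ and using 2.6(a), we may assume that $T''=T$ and
$Q_{v''}=Q_v$. Then $\eta_{v''}=\eta_v$ by 3.2(c), so $r_{v''}(\kappa_0)\ne0$.
Thus $\kappa_0$ satisfies (i).

The extensions satisfying (i) all agree on $Q_v$. So they are exactly the twists
of $\kappa_0$ by characters of order prime to $p$. Since $\dim\eta$ is a power of
$p$, exactly one of them satisfies (ii). The proposition is proved.

\medskip
Let $T$ be a rational torus of $L$. Let $O$ be an orbit on $\Psi$ of the group
generated by $F$ and $-1$. Write $|O|=2d$ and choose $\alpha\in O$. We set
$\sigma_O=-1$ if $-\alpha$ is in the $F$-orbit of $\alpha$, and $\sigma_O=1$
otherwise. For $s\in T_*^F$ we have $\alpha(s)^{q^d-\sigma_O}=1$. We set
$$\sigma_T=\prod_O\sigma_O,\qquad
\epsilon_T(s)=\prod_O\alpha(s)^{(q^d-\sigma_O)/2}\in\{\pm1\}\quad(p\ne2),$$
and $\epsilon_T=1$ if $p=2$. Let $\kappa_M$, $\epsilon_T^M$ be the analogues of
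$\kappa$, $\epsilon_T$ for $M$.

\begin{st}{Lemma 3.4} (a) If $s\in T_*^F$ and $\alpha(s)\ne1$ for all
$\alpha\in\Psi$, then $\tr(s,\kappa)=\sigma_T\epsilon_T(s)$.

(b) We have $r_v(\kappa)=\kappa_M\otimes\delta$, where $\delta$ is a character of
$S_M^F$ of order prime to $p$. For every rational torus $T$ of $L_M$, the
restriction of $\delta$ to $T_*^F$ is $\epsilon_T\epsilon_T^M$.

(c) If $p\ne2$ and $T$ splits over $K_n$, then
$\epsilon_T\circ\Nm=\prod_{\alpha\in\Psi/\pm1}\alpha^{(q^n-1)/2}$.
\end{st}
By 2.5(c), $X^F$ is the orthogonal sum of subgroups $X_O^F$ of order $q^{2d}$. Let
$H_O$ be the inverse image of $X_O^F$ in $H^F/\ker\hth$. Then
$\eta=\bigotimes_O\eta_O$, where $\eta_O$ is a representation of $H_O$ of
dimension $q^d$. The group $T_*^F$ has order prime to $p$, so it acts on $H_O$
through the cyclic group $C=\alpha(T_*^F)$, and $\eta_O$ extends to
$C\ltimes H_O$. An element $c\ne1$ of $C$ fixes no nonzero vector of $X_O^F$. The
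space $\operatorname{End}(\eta_O)$ is a sum of lines indexed by $X_O^F$ and
permuted by $c$. Hence $|\tr(c,\eta_O)|^2=1$.

Let $m_\chi$ be the multiplicity in $\eta_O$ of the character $\chi$ of $C$, and
let $a=(q^d-\sigma_O)/|C|\in\ZZ$. We have $\sum m_\chi=q^d$ and
$|C|\sum m_\chi^2=q^{2d}+|C|-1$. Hence
$$\sum_\chi(m_\chi-a)=\sigma_O,\qquad\sum_\chi(m_\chi-a)^2=1.$$
So we can choose the extension such that its restriction to $C$ is
$a\,\mathrm{Reg}+\sigma_O\cdot1$, where $\mathrm{Reg}$ is the regular
representation. Its determinant on $C$ is $c\mapsto c^{(q^d-\sigma_O)/2}$ for
$p\ne2$, and is trivial for $p=2$. The tensor product $\kappa'$ of these
extensions is an extension of $\eta$ to $T_*^FH^F$, with determinant $\epsilon_T$
on $T_*^F$. Both $\kappa'\otimes\epsilon_T$ and $\kappa$ have trivial determinant
on $T_*^F$. Hence they are equal on $T_*^FH^F$. This proves (a).

We prove (b). By 3.2 and the transitivity in 3.1, $r_v(\kappa)$ is an extension of
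$\eta_M$ which satisfies 3.3(i). This gives the first assertion. If $O$ does not
consist of roots of $M$, then $\sigma_O=1$ and $N_H$ fixes a line in $\eta_O$. Let
$\chi$ be the character of $C$ on this line. Since $\eta_O$ is induced from the
line, its restriction to $C$ is $\chi\otimes(a\,\mathrm{Reg}+1)$. So $\chi=1$.
Therefore $(\kappa')^{N_H}$ is the analogue of $\kappa'$ for $M$, and (b) follows.

We prove (c). Let $\alpha\in O$ and $t\in T_*^{F^n}$. We have
$$\alpha(\Nm t)=\prod_{i=0}^{d-1}(F^{-i}\alpha)(t)^{q^ib},\qquad
b=\sum_{j=0}^{n/d-1}(\sigma_Oq^d)^j=\pm\frac{q^n-1}{q^d-\sigma_O}.$$
It remains to raise this to the power $(q^d-\sigma_O)/2$.

\sh{3.5} Let $(T,\theta)$ be a pair and let $x\in A(T)^F$. Form the datum attached
to $(T,\theta|_{T_1^F},x)$. We define a virtual representation of $L^F$ by
$$R_x(T,\theta)=\sigma_T\,\kappa\otimes
R_{T_*}^S(\epsilon_T\cdot\theta|_{T_*^F}),$$
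where $R_{T_*}^S$ is Deligne--Lusztig induction \cite{DL}.

We say that an irreducible representation $\tau$ of $L^F$ {\it belongs to} the
datum if $J^F$ acts on it by $\hth$. Then $\tau=\kappa\otimes E$ for a unique
irreducible representation $E$ of $S^F$. By \cite[7.7]{DL} and 2.6, $\tau$ occurs
in some $R_x(T,\theta)$, where $T$ is a rational torus of $L$ and $\theta$ extends
$\hth|_{T_1^F}$. Let $[\tau]$ be the geometric conjugacy class of $(T,\theta)$.

This is well defined. Indeed, let $(T',\theta')$ be another choice. By
\cite[6.3]{DL}, for a suitable $n$ some element of $S^{F^n}$ takes
$(T_*,(\epsilon_T\theta)\circ\Nm)$ to $(T'_*,(\epsilon_{T'}\theta')\circ\Nm)$. By
2.6(a) over $K_n$, it lifts to an element of $L^{F^n}$ which takes $T$ to $T'$.
The lift fixes $\hth_n$, and by 3.4(c) it takes $\epsilon_T\circ\Nm$ to
$\epsilon_{T'}\circ\Nm$. So it takes $\theta_n$ to $\theta'_n$.

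\begin{st}{Lemma 3.6} If $\tau_M$ is an irreducible constituent of $r_v(\tau)$,
then $[\tau_M]\subset[\tau]$.
\end{st}
Write $\tau=\kappa\otimes E$. By 3.2(b) and 3.4(b) we have
$r_v(\tau)=\kappa_M\otimes\delta\otimes E^{N_S}$. So
$\tau_M=\kappa_M\otimes\delta\otimes E_0$ with $E_0\subset E^{N_S}$. Let
$(T,\theta)$ define $[\tau_M]$, so that $\delta\otimes E_0$ occurs in
$R_{T_*}^{S_M}(\epsilon_T^M\theta)$. Since $\delta$ is trivial on unipotent
elements, \cite[4.2]{DL} shows that $E_0$ occurs in
$R_{T_*}^{S_M}(\epsilon_T\theta)$. Parabolic induction preserves geometric series
\cite[6.2, 8.2]{DL}. So $E$ is in the geometric series of
$(T_*,\epsilon_T\theta)$. The argument in 3.5 now gives $(T,\theta)\in[\tau]$.

\medskip
For a representation $V$ of $G(K)$ let $V[x]$ be the subspace on which $J_x^F$
acts by $\hth$. Let $V_N$ be the space of $N(K)$-coinvariants.

\begin{st}{Proposition 3.7} The projection $V\to V_N$ maps $r_v(V[x])$
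isomorphically onto the subspace of $V_N$ on which $J_M^F$ acts by $\hth$.
\end{st}
Let $y_t=x+tv$. We use the data at the points $y_t$ attached to
$(T,\hth|_{T_1^F})$. They are locally constant in $t$ outside a discrete set. For
any $s$ and small $t>0$ we have $V[y_{s\pm t}]=r_{\pm v}(V[y_s])$. Using the
notation of 3.1 at $y_s$, write $V[y_s]=\kappa\otimes E$. Then
$$V[y_{s-t}]=\eta^{N^-_H}\otimes E^{N^-_S},\qquad
V[y_{s+t}]=\eta^{N_H}\otimes E^{N_S}.$$
Averaging over $N_L$ maps the first space to the second. By 3.2(b) it is the
tensor product of the averages over $N_H$ and over $N_S$. The first is bijective
by 3.2(a), and the second by the theorem of Howlett and Lehrer \cite{HL}.

Composing these maps we see that, for $t<t'$ outside the discrete set, averaging
over $(N\cap J_{y_{t'}})^F$ is a bijection $V[y_t]\to V[y_{t'}]$. It commutes with
the projection to $V_N$. These groups exhaust $N(K)$ as $t'\to\infty$. Hence
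$V[y_t]\to V_N$ is injective.

An element of $V_N$ on which $J_M^F$ acts by $\hth$ lifts to a vector of $V$ with
the same property. For large $t'$ this vector is fixed by
$(N^-\cap J_{y_{t'}})^F$. By 2.4(a), its average over $(N\cap J_{y_{t'}})^F$ lies
in $V[y_{t'}]$. This proves surjectivity.

\section{Intertwining}

\sh{4.1} In 4.1--4.3 we assume that $T$ is split over $K$. All groups are groups
of $K$-points, and we omit the exponent $F$. A point $y\in A(T)$ is {\it generic}
if $2\alpha(y)\notin\ZZ$ for all $\alpha\in\Phi$. Then $L_y=T_0J_y$. Let $B=TN$ be
a Borel subgroup. By 3.7:

(a) {\it for generic $y$ and any representation $V$, the map $V[y]\to V_N$ is
injective.}

Let $\theta,\theta'$ be characters of $T_1$. Let $\mathcal N$ be the set of
$\nu\in N_G(T)$ which take $\theta'$ to $\theta$. Objects attached to $\theta'$
carry a prime. We say that $g\in G$ {\it intertwines} $(J,\hth)$ and $(J',\hth')$
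if $\hth(j)=\hth'(g^{-1}jg)$ for all $j\in J\cap gJ'g^{-1}$.

\begin{st}{Proposition 4.2} Let $y,y'$ be generic, $J=J_y$, $J'=J'_{y'}$. If $g$
intertwines $(J,\hth)$ and $(J',\hth')$, then $g\in J\mathcal NJ'$.
\end{st}
We compare the intertwining space with a space of functions on $N\backslash G$, as
is done for Iwahori subgroups in \cite{HKP}. We first show:

(a) {\it if a function $f$ on $G$ satisfies $f(utgj)=\theta(t)f(g)\hth'(j)$ for
$u\in N$, $t\in T_1$, $j\in J'$, then it is supported on $N\mathcal NJ'$.}

\noindent Extend $\theta$ to a character $\chi$ of $B/N$ and let
$V=\Ind_B^G\chi$. The dimension of the $\hth'$-eigenspace of $J'$ in $V$ is the
number of double cosets $BgJ'$ such that $\chi(b)=\hth'(g^{-1}bg)$ on
$B\cap gJ'g^{-1}$. By 2.4(a), the double cosets $B\nu J'$ with
$\nu\in\mathcal N/T$ have this property. They are distinct, since $J'$ lies in an
Iwahori subgroup. On the other hand, $V_N$ is the sum of the characters $w\theta$
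($w\in W$) as a $T_1$-module \cite[2.12]{BZ}. By 4.1(a), the dimension in question
is therefore at most $|\mathcal N/T|$. So no other double coset has the property.
If $f(g)\ne0$, then $BgJ'$ has it, because the pro-$p$ group $B\cap gJ'g^{-1}$ is
contained in $T_1N$. This proves (a).

Let $d$ be the distance on the building and let $\rho>0$. The set
$\mathcal N_\rho=\{\nu\in\mathcal N;d(y,\nu y')\le\rho\}/T_1$ is finite. Let
$\mathcal H_\rho$ be the space of functions $h$ on $G$, supported on the compact
set $\{g;d(y,gy')\le\rho\}$, such that $h(jgj')=\hth(j)h(g)\hth'(j')$ for
$j\in J$, $j'\in J'$. We set
$$h^N(g)=\int_Nh(ug)\,du.$$
If $h^N=0$, then $h$ has zero image in the $N$-coinvariants of $C_c^\infty(G)$ for
left translation. Then $h=0$, by 4.1(a) applied to $\theta^{-1}$. So $h$ is
determined by $h^N$, hence, by (a), by the values $h^N(\nu)$, $\nu\in\mathcal N$.

If $h^N(\nu)\ne0$, then $d(y,u\nu y')\le\rho$ for some $u\in N$. The retraction of
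the building onto $A(T)$ along the $N$-orbits does not increase distances. So
$d(y,\nu y')\le\rho$. We conclude that
$$\dim\mathcal H_\rho\le|\mathcal N_\rho|.$$

By 2.5(b), each double coset $J\nu J'$ with $\nu\in\mathcal N_\rho$ supports a
nonzero element of $\mathcal H_\rho$. These double cosets are distinct, by the
Bruhat decomposition for $P_y^+,P_{y'}^+$. Hence they are the only ones that
support an element of $\mathcal H_\rho$. As $\rho$ is arbitrary, the proposition
follows.

\begin{st}{Proposition 4.3} Let $x,x'\in A(T)$ be arbitrary. If $g$ intertwines
$(J_x,\hth)$ and $(J'_{x'},\hth')$, then $g\in L_x\mathcal NL'_{x'}$.
\end{st}
Let $y$ be generic and close to $x$, so that $J_x\subset J_y\subset L_x$. We show:

(a) {\it Let $\psi$ be a character of a pro-$p$ subgroup $Q$ of $G$ which agrees
with $\hth_x$ on $Q\cap J_x$. After conjugating $(Q,\psi)$ by an element of $L_x$,
$\psi$ agrees with $\hth_y$ on $Q\cap J_y$.}

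\noindent Conjugation by $L_x$ preserves the hypothesis. The image of $J_y$ in the
finite group $S_x$ is the unipotent radical of a Borel subgroup. The image of
$Q\cap L_x$ is a $p$-group, so we may assume that it lies in the opposite
unipotent radical. Then $Q\cap J_y=Q\cap D$, where $D=J_y\cap H_x$. This remains
true after conjugating $Q$ by $H_x$, and $D$ is normal in $H_x$. The character
$\psi\hth_y^{-1}$ of $Q\cap D$ is trivial on $Q\cap J_x$, so it extends to a
character $\xi$ of the abelian group $D/J_x$. By 2.5(c) there is $h\in H_x$ with
$\hth_y(hjh^{-1})=\xi(j)\hth_y(j)$ for all $j\in D$. Conjugation by $h$ gives (a).

We apply (a) to $Q=gJ'_{x'}g^{-1}$, and then once more with the two sides
exchanged. We find an element of $L_xgL'_{x'}$ which intertwines $(J_y,\hth)$ and
$(J'_{y'},\hth')$, where $y'$ is generic and close to $x'$. It remains to use 4.2.

\medskip
We now return to the notation of \S2, with no splitting assumption over $K$.

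\begin{st}{Proposition 4.4} Let $(L,J,\hth)$, $(L',J',\hth')$ be data at $x,x'$
such that $\hth=\hth'$ on $(J\cap J')^F$. Then $L$ and $L'$ have a common rational
torus $T''$. The two data are attached to $(T'',\theta'',x)$ and
$(T'',\theta'',x')$ for one and the same $\theta''$.
\end{st}
Consider the local system $\cM\otimes\cM'^{-1}$ on $J\cap J'$ (modulo a small
congruence subgroup). Its trace functions are the characters
$t_m=\hth_m\hth_m'^{-1}$. By 2.5(a) they are trivial on the identity component.
Choose $m$ such that each component contains a point $j$ fixed by $F^m$. Then
$t_{mk}(j)=t_m(j)^k$, and $t_m(j)$ is a root of unity. So $t_n=1$ for sufficiently
divisible $n$.

We may assume that the tori $T,T'$ which define the data split over $K_n$. Then
$T'=gTg^{-1}$ with $g\in G(K_n)$. We apply 4.3 over $K_n$ to the first datum and
to the conjugate by $g^{-1}$ of the second. We get $g=l\nu(g^{-1}l'g)^{-1}$ with
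$l\in L$, $l'\in L'$, $\nu\in N_G(T)$. Thus $l'g=l\nu$, and
$\tilde T=lTl^{-1}=l'T'l'^{-1}$ is a torus of both $L$ and $L'$.

The identity component $\Gamma$ of $L\cap L'$ is $F$-stable, and $\tilde T_*$ is a
maximal torus of $\Gamma$. By Lang's theorem some $\Gamma$-conjugate of
$\tilde T_*$ is $F$-stable. Its centralizer $T''$ in $G$ is a common rational
torus. Since $T''_1\subset J\cap J'$, the characters $\hth,\hth'$ have the same
restriction $\theta''$ to $T_1''^F$. We conclude by 2.6(b).

\section{The character formula}

\sh{5.1} Let $\lambda$ be a geometric conjugacy class of pairs. We define
$\Irr_\lambda$ to be the set of irreducible representations of $G(K)$ which
contain some $\tau$, belonging to some datum, with $[\tau]=\lambda$. We call
$\tau$ {\it cuspidal} if $r_v(\tau)=0$ for every direction $(T,v)$ with $v$ not
central.

\begin{st}{Proposition 5.2} Let $\tau,\tau'$ belong to data at $x,x'$. Assume
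that $\Hom_{(L\cap L')^F}(\tau,\tau')\ne0$. Then $[\tau]=[\tau']$. If one of
$\tau,\tau'$ is cuspidal, then $x'-x$ is central, the two data coincide and have
the same tori, and $\tau\cong\tau'$.
\end{st}
By 4.4 both data come from one $(T,\theta)$, and $x'=x+v$ with
$v\in Y^F\otimes\RR$. Let $M,N,N^-$ be defined by $v$. The data for $M$ at $x$ and
at $x'$ are the same. Comparing excesses, we have $N\cap L\subset J'$ and
$N^-\cap L'\subset J$. By 2.5(b), $(N\cap L)^F$ acts trivially on $\tau'$ and
$(N^-\cap L')^F$ acts trivially on $\tau$. So a nonzero intertwining map factors
through a nonzero $L_M^F$-map $r_v(\tau)\to r_{-v}(\tau')$. By 3.6,
$[\tau]=[\tau']$. In the cuspidal case $v$ must be central, and the remaining
assertions follow.

\begin{st}{Lemma 5.3} Let $\tau$ be cuspidal. Let $\tilde L$ be the set of
elements of $G(K)$ which intertwine $\tau$ with itself.

(a) $\tilde L$ is a group which normalizes the datum and fixes $\tau$. It contains
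$Z(K)L^F$ with index at most $|W|$.

(b) The irreducible representations $V$ of $G(K)$ containing $\tau$ are the
representations compactly induced from the irreducible representations
$\tilde\tau$ of $\tilde L$ containing $\tau$. They are supercuspidal, and
$\langle V,\tau\rangle\le|W|$.
\end{st}
The first assertion of (a) follows from 5.2. Let $T$ be a rational torus of $L$.
Any $g\in\tilde L$ permutes the tori of $L$, so $g=l\nu$ with $l\in L$,
$\nu\in N_G(T)(\uK)$. If $g,g'$ give elements $\nu,\nu'$ with the same image in
$W$, then $g'g^{-1}\in LtL$, where $t\in T(\uK)$ moves $x$ by an $F$-fixed central
vector. Then $t\in Z(K)T_0$, so $g'g^{-1}\in Z(K)L^F$. This proves (a).

The intertwining set of $\tilde\tau$ is $\tilde L$, which is open and compact
modulo the centre. So the compactly induced representation is irreducible and
supercuspidal. (This standard criterion is \cite[11.4]{BH}, whose proof holds for
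any $G$.) By Frobenius reciprocity, every $V$ containing $\tau$ arises in this
way. By Mackey's formula,
$\langle V,\tau\rangle=\langle\tilde\tau,\tau\rangle$, which is at most the index
in (a). This proves (b).

\medskip
For $\theta=1$ and $V$ of depth zero, the next result is essentially
\cite[4.5]{KmL}. Haar measures of compact groups have total mass $1$.

\begin{st}{Proposition 5.4} Let $V$ be irreducible and $\gamma\in T_{cvr}$. Let
$\theta$ be a character of $T_1^F$ and let $(L,J,\hth)$ be attached to
$(T,\theta,x)$. Then
$$\int_{T_1^F}\phi_V(\gamma t)\theta(t)^{-1}dt=\tr(\gamma,V[x]).$$
\end{st}
Write $\gamma=s\gamma_1$ with $s\in T_*^F$, $\gamma_1\in T_1^F$. By 2.4(a), the
centralizer of $s$ in $J^F$ is $T_1^F$. Let $\bar J$ be the quotient of $J^F$ by a
small congruence subgroup. The order of $s$ is prime to $p$, so its centralizer in
$\bar J$ is the image $\bar T_1$ of $T_1^F$. By the Schur--Zassenhaus theorem, the
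$p'$-part of any element of $s\bar J$ is $\bar J$-conjugate to $s$. Hence
$(j,t)\mapsto j\gamma tj^{-1}$ is a bijection
$\bar J/\bar T_1\times\bar T_1\to\gamma\bar J$.

In the limit, the same formula gives a surjection $J^F\times T_1^F\to\gamma J^F$
which preserves the measures. In particular $\gamma J^F$ consists of regular
semisimple elements, so that
$$\tr(\gamma,V[x])=\int_{J^F}\phi_V(\gamma j)\hth(j)^{-1}dj.$$
Since $\hth$ is $\gamma$-invariant, we have
$\hth(\gamma^{-1}j\gamma tj^{-1})=\theta(t)$. The proposition follows.

\medskip
We can now prove our main results.

\begin{st}{Theorem 5.5} (a) The sets $\Irr_\lambda$ are pairwise disjoint, and
each is a union of Bernstein components. Any supercuspidal representation in one
of them is compactly induced from an open subgroup which is compact modulo the
centre.

(b) Let $V$ be any irreducible representation of $G(K)$, $T$ a rational torus and
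$x\in A(T)^F$. For a character $\theta$ of $T_0^F$ set
$m_V(T,\theta)=\langle V,R_x(T,\theta)\rangle\in\ZZ$. Then
$$\phi_V(\gamma)=\sum_\theta m_V(T,\theta)\,\theta(\gamma)
\quad\text{for all }\gamma\in T_{cvr}.$$

(c) If $m_V(T,\theta)\ne0$, then $V\in\Irr_\lambda$, where $\lambda$ is the class
of $(T,\theta)$. The sum in (b) has at most $|W|$ nonzero terms, and
$\sum_\theta|m_V(T,\theta)|\le|W|^4$.
\end{st}
We prove (a). If an irreducible $V$ contains $\tau$ and $\tau'$, then some element
of $G(K)$ intertwines them. By 5.2, applied to $\tau$ and a conjugate of $\tau'$,
we have $[\tau]=[\tau']$. This proves disjointness.

Let $V$ contain $\tau$. Choose a direction $(T,v)$ with $r_v(\tau)\ne0$ and $M$
minimal. Let $\tau_M$ be an irreducible constituent of $r_v(\tau)$. It is cuspidal
for $M$, by the transitivity in 3.1. By 3.7, $V_N$ has an irreducible subquotient
$V_0$ containing $\tau_M$. By 5.3, $V_0$ is supercuspidal. Thus $(M,V_0)$
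determines the Bernstein component of $V$. If $V$ is supercuspidal, then $M=G$,
and $V$ is compactly induced by 5.3.

Let $V'$ be irreducible in the same component. There is a parabolic $K$-subgroup
$MN'$ such that an unramified twist of $V_0$ is a subquotient of $V'_{N'}$. It is
defined by a direction $(T,v')$. By 3.7, $r_{v'}(V'[x])$ contains $\tau_M$. By
3.6, $V'[x]$ contains some $\tau'$ with $[\tau']=[\tau]$. This proves (a).

We prove (b). Write $\gamma=s\gamma_1$ as before. The function
$t\mapsto\phi_V(\gamma t)$ on $T_1^F$ is locally constant. By 5.4 and Fourier
inversion, $\phi_V(\gamma)$ is the sum, over the characters $\theta^+$ of $T_1^F$,
of the traces of $\gamma$ on the corresponding spaces $V[x]$. Write
$V[x]=\kappa\otimes E$. By 3.4(a),
$\tr(\gamma,\kappa)=\sigma_T\epsilon_T(s)\theta^+(\gamma_1)$. The element $s$ is
regular semisimple in $S$, so \cite[7.6]{DL} gives
$$\tr(s,E)=\sum_\chi\langle E,R_{T_*}^S(\chi)\rangle\chi(s),$$
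where $\chi$ runs over the characters of $T_*^F$. We multiply these formulas and
put $\theta=\epsilon_T\chi\otimes\theta^+$. This gives (b).

We prove (c). The first assertion follows from the definitions, and the second
from (a) and 1.3. Let $V,\tau,\tau_M$ be as in the proof of (a). Then $V$ is a
subquotient of a representation induced from a supercuspidal representation of
$M(K)$. So $V_N$ has length at most $|W|$ \cite[2.12]{BZ}. By 3.7 and 5.3(b),
$$\langle V,\tau\rangle\le\langle V_N,\tau_M\rangle\le|W|^2.$$
By \cite[6.8]{DL}, $\sum_\tau\langle\tau,R_x(T,\theta)\rangle^2\le|W|$. Hence
$|m_V(T,\theta)|\le|W|^3$, and (c) follows.

\medskip
Let $T$ be an elliptic rational torus. A character $\theta$ of $T(K)$ is {\it in
general position} if its restriction to $T_0^F$ has trivial stabilizer in
$W_T=N_G(T)(K)/T(K)$. We denote this restriction again by $\theta$.

\begin{st}{Theorem 5.6} Let $T$ be elliptic, $\theta$ in general position and
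$x\in A(T)^F$.

(a) For a sign $\zeta$, $\tau=\zeta R_x(T,\theta)$ is an irreducible
representation of $L^F$. It extends to $Z(K)L^F$, with $Z(K)$ acting by $\theta$.
The representation $\pi(T,\theta)$ of $G(K)$ compactly induced from this extension
is irreducible and supercuspidal.

(b) For any rational torus $T'$ and any $\gamma\in T'_{cvr}$ we have
$$\phi_{\pi(T,\theta)}(\gamma)=\zeta\sum_{g\in G(K)/T(K);\ gTg^{-1}=T'}
\theta(g^{-1}\gamma g).$$

(c) Two such representations $\pi(T,\theta)$, $\pi(T',\theta')$ are isomorphic if
and only if $(T,\theta)$, $(T',\theta')$ are conjugate under $G(K)$.
\end{st}
Let $(T',\theta')$, $(T'',\theta'')$ be two pairs which give the same datum, with
the same tori. By \cite[6.8]{DL} and 2.6(a),
\begin{equation*}
\langle R_x(T',\theta'),R_x(T'',\theta'')\rangle
=|\{l\in L^F/T_0'^F;\ l\text{ takes }(T',\theta')\text{ to }(T'',\theta'')\}|.
\tag{d}
\end{equation*}
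Hence $\pm R_x(T,\theta)$ is irreducible, say $\tau=\kappa\otimes E$.

Since $Y^F$ is central, $T_*$ lies in no proper $F$-stable parabolic subgroup of
$S$. So $E$ is cuspidal \cite[8.3]{DL}. Let $(T',v)$ be a direction with $N_S=1$.
Then $v$ is an $F$-fixed real cocharacter of the centre of $S$. Hence it lies in
$Y^F\otimes\RR$, and it is central. It follows that $\tau$ is cuspidal.

Let $g\in\tilde L$. By the uniqueness in 3.3, $g$ takes $R_x(T,\theta)$ to
$R_x(gTg^{-1},{}^g\theta)$. As $g$ fixes $\tau$, (d) shows that some element of
$L^Fg$ fixes $(T,\theta)$. This element lies in $T(K)=Z(K)T_0^F$. Thus
$\tilde L=Z(K)L^F$. The group $Z(K)\cap L^F\subset T_0^F$ acts on $\tau$ by
$\theta$, because its part of order prime to $p$ acts trivially in $\kappa$ and in
$\epsilon_T$. So (a) follows from 5.3.

Let $V=\pi(T,\theta)$. Let $(T',\theta')$ be any pair, with datum $(L',J',\hth')$
at some $x'$. We compute $m_V(T',\theta')$ by Mackey's formula, as a sum over the
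double cosets $L'^Fg\tilde L$. By 5.2, only those $g$ contribute which take the
datum of $(T,\theta)$ to that of $(T',\theta')$. The contribution of such a double
coset is given by (d). Moreover, any $g$ which takes $(T,\theta)$ to
$(T',\theta')$ takes one datum to the other, since $x'-gx$ is then central.
Therefore
$$m_V(T',\theta')=\zeta\,|\{g\in G(K)/T(K);\
g\text{ takes }(T,\theta|_{T_0^F})\text{ to }(T',\theta')\}|.$$
With 5.5(b) this gives (b). Together with the action of $Z(K)$, it gives (c).

\begin{st}{Theorem 5.7} Assume that $q>2|W||\Phi|+1$. Let $V$ be an irreducible
representation of $G(K)$.

(a) We have $V\in\Irr_\lambda$ if and only if, for some rational torus $T$, the
restriction of $\phi_V$ to $T_{cvr}$ is nonzero and is a linear combination of
characters $\theta$ with $(T,\theta)\in\lambda$.

(b) Let $(T,\theta)$ be as in 5.6. Assume that $Z(K)$ acts on $V$ by $\theta$, and
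that $\phi_V$ is a nonzero multiple of $\sum_{w\in W_T}\theta^w$ on $T_{cvr}$. Then
$V\cong\pi(T,\theta)$.
\end{st}
We first show:

(c) {\it any set of at most $2|W|$ characters of $T_0^F$ is linearly independent
on $T_{cvr}$.}

\noindent Let $m$ be the order of the root $\alpha$ as a character of $T_*^F$.
Then $m\alpha=(qw-1)\mu$, where $\mu$ is a nonzero character of $T$ in the span of
$\Phi$, and $w$ is the automorphism of $\Phi$ given by Frobenius. Take the
invariant norm for which the long roots of each component have length $1$. There
is a long root $\beta$ such that $\mu$ takes a nonzero integer value on
$\beta^\vee$. So $|\mu|\ge1/2$ and $m\ge(q-1)/2$. Hence the complement of
$T_{cvr}$ in $T_0^F$ has measure at most $|\Phi|/(q-1)<1/(2|W|)$. The Gram matrix
of our characters on $T_{cvr}$ is therefore $1-A$, where $A$ is positive
semidefinite of trace $<1$. It is invertible, which proves (c).

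Suppose that $\phi_V=\sum a_\theta\theta$ on $T_{cvr}$, with at most $|W|$ terms.
By (c) and 5.5(b),(c), we have $a_\theta=m_V(T,\theta)$. This gives the
sufficiency in (a). In (b) it shows that $V$ contains the representation $\tau$ of
5.6, and then $V\cong\pi(T,\theta)$ by Frobenius reciprocity.

Finally let $V\in\Irr_\lambda$. For some datum we have $V[x]=\kappa\otimes E$ with
$E\ne0$. The regular character of $S^F$ is a linear combination of
Deligne--Lusztig characters \cite[7.5]{DL}. So $m_V(T,\theta)\ne0$ for some
rational torus $T$ of $L$ and some $\theta$. By 5.5 and (c), the restriction of
$\phi_V$ to $T_{cvr}$ has the required form. The theorem is proved.

\section{Examples and comments}

\sh{6.1} For $\theta=1$ we have $L_x=P_x$, $J_x=P_x^+$ and $\kappa=1$. The
corresponding set $\Irr_\lambda$ consists of the unipotent representations. For
these, 5.5 says that $\phi_V$ is constant on $T_{cvr}$, equal to the multiplicity
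of $R_{T_*}^S(1)$ in the $(P_x^+)^F$-fixed vectors. This is the formula behind
\cite[4.6, 4.8]{KmL}. For $q$ as in 5.7 we obtain a converse: an irreducible
representation whose character is a nonzero constant on one set $T_{cvr}$ is
unipotent. For supercuspidal representations, a characterization of this kind is
given in \cite{CO} under hypotheses on $p$.

\sh{6.2} Let $G=Sp_4$, $p=2$ and $q\ge4$. Let $U$ be the norm one torus of $K_2/K$
and let $T=U\times U$. Let $\omega$ be a character of order $2$ of $U_1^F$. Let
$\chi_1,\chi_2$ be characters of $U_*^F$ such that the four characters
$\chi_1^{\pm1},\chi_2^{\pm1}$ are distinct. Then
$\theta=\omega\chi_1\otimes\omega\chi_2$ is in general position.

The coroots of the long roots are $\pm e_1,\pm e_2$, and those of the short roots
are $\pm e_1\pm e_2$. So $c_\alpha=0$ exactly when $\alpha$ is short. The short
roots do not form a closed subsystem of $\Phi$. Thus $\alpha\mapsto c_\alpha/2$ is
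not concave, and $\theta$ has no Howe factorization along twisted Levi subgroups.
Theorem 5.6 applies nevertheless. At a hyperspecial point, $S_x$ is the subgroup
$SO_4$ of $Sp_4$, which exists only in characteristic $2$.

\sh{6.3} By the Langlands correspondence for tori, a class $\lambda$ determines a
conjugacy class of homomorphisms from the inertia group of $K$ into a maximal
torus of the dual group. One expects this to be the restriction to inertia of the
Langlands parameter of every $V\in\Irr_\lambda$. We do not prove this. For Yu's
supercuspidal representations, the restriction to inertia of the Fargues--Scholze
parameter is studied in \cite{CF}. It would also be desirable to express the
integers $m_V(T,\theta)$ in terms of the dual group, in the spirit of
\cite[\S5]{KmL}.

\end{document}
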